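\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The degree of Birkhoff standard forms]{Birkhoff standard forms, irreducible constituents, and vector bundles on the projective line}
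\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 34M35, Secondary 34M50, 14H60}

\begin{abstract}
We study how far the Poincar\'e rank of a linear differential system must be raised if the system is to be put in Birkhoff standard form by a meromorphic transformation. A system of size $n$ and Poincar\'e rank $r$ whose irreducible constituents have size at most $m$ is shown to have a standard form of degree at most $r+\lceil (mr+6)/n\rceil$. For $2\le m\le n/2$ we construct such systems with no standard form of degree less than $r+((m-2)r-2)/(n-1)$. In this range the optimal degree is therefore $r(1+m/n)$, up to rounding, for large $n$. In particular, the increase in Poincar\'e rank is unbounded, and it can be as large as $r/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A(z)$ be an $n\times n$ matrix, meromorphic near $z=\infty$ with a pole of order $r\geq 1$, and consider the system
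\begin{equation}\label{eqn:system}
z\frac{dy}{dz}=A(z)\,y\ .
\end{equation}
The integer $r$ is its \emph{Poincar\'e rank}. Two systems are \emph{meromorphically equivalent} if they are related by a substitution $y\mapsto T(z)y$, with $T$ and $T^{-1}$ meromorphic at $\infty$. A system is in \emph{Birkhoff standard form of degree $\rho$} if its matrix is a polynomial in $z$ of degree $\rho$. Birkhoff \cite{Birkhoff} asserted that \eqref{eqn:system} can be brought to a standard form of degree $r$, even with $T$ holomorphic and invertible at $\infty$. Gantmacher \cite{Gantmacher} and Masani \cite{Masani} gave counterexamples to this assertion.

With meromorphic $T$, a standard form of \emph{some} degree always exists. \emph{Birkhoff's problem} asks whether one can be found without raising the Poincar\'e rank (see \cite{Balser:book} for an account). The answer is yes if the leading coefficient of $A$ has distinct eigenvalues (Turrittin \cite{Turrittin}), if $n=2$ (Jurkat--Lutz--Peyerimhoff \cite{JLP}), and if $n=3$ (Balser \cite{Balser:3}). Bolibruch \cite{Bolibruch:irr} proved it for irreducible systems of any size, and he obtained partial results for $n=4,5$ in \cite{Bolibruch:small}.

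The difficulty thus lies with reducible systems. In this paper we treat the quantitative form of the problem: what is the least degree of a standard form? It turns out that the worst case is governed by the ratio between the size of the largest irreducible constituent and the size of the system. We now state the results.

\subsection{An upper bound}
Every system is meromorphically equivalent to a block triangular one whose diagonal blocks cannot be triangularized further. These blocks are the \emph{irreducible constituents}, and their sizes are well defined up to order.

\begin{theorem}\label{thm:upper}
A system of size $n$ and Poincar\'e rank $r\ge1$ whose irreducible constituents have size at most $m$ is meromorphically equivalent to a Birkhoff standard form of degree at most
$$
r+\left\lceil \frac{mr+6}{n}\right\rceil\ .
$$
\end{theorem}

\noindent No hypothesis is made on the formal type or on the monodromy. For example, degree $r+1$ suffices as soon as $n\geq mr+6$.

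\subsection{Sharpness}
The term $mr/n$ in Theorem \ref{thm:upper} cannot be avoided.

\begin{theorem}\label{thm:lower}
Let $r\ge 1$ and $2\le m\le n/2$. There is a system of size $n$ and Poincar\'e rank $r$, with irreducible constituents of size at most $m$, such that the degree $\rho$ of every meromorphically equivalent standard form satisfies $\rho\ge r$ and
$$
\rho\ \geq\ r+\frac{(m-2)r-2}{n-1}\ .
$$
\end{theorem}

The systems are explicit, and their entries are Laurent polynomials with rational coefficients (see Section \ref{sec:examples}). Let $\exc(n,m,r)$ denote the least integer $a$ such that every system as in Theorem \ref{thm:upper} has a standard form of degree at most $r+a$.

\begin{corollary}\label{cor:excess}
For $r\geq 1$ and $2\le m\le n/2$,
$$
\left\lceil\frac{(m-2)r-2}{n-1}\right\rceil\ \le\ \exc(n,m,r)\ \le\ \left\lceil \frac{mr+6}{n}\right\rceil\ ,
$$
and the two bounds differ by at most one if $n\geq 2r+8$. If $r$ is fixed, $n\to\infty$, and $m/n\to\theta$ with $\theta r\notin\ZZ$, then eventually $\exc(n,m,r)=\lceil\theta r\rceil$.
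\end{corollary}

Taking $m=n/2$ shows that Birkhoff's problem has a negative answer even if the Poincar\'e rank is allowed to grow by a fixed constant, or by any fixed factor less than $3/2$.

\begin{corollary}\label{cor:three-halves}
For every $r\geq1$ and every even $n\geq 3r+6$, there is a system of size $n$ and Poincar\'e rank $r$, with exactly two irreducible constituents, that has no standard form of degree less than $3r/2$.
\end{corollary}

\begin{remark}
For $m>n/2$ we do not determine the optimal degree. Theorem \ref{thm:upper} still applies, as does the lower bound for $\lfloor n/2\rfloor$, but the two no longer match.
\end{remark}

\subsection{Cyclic modifications}
Following Bolibruch (cf.\ \cite{AB,Sabbah}), we view a standard form as a connection on the trivial bundle over $\PP^1$ with a logarithmic pole at $0$. To prove Theorem \ref{thm:upper} we start from a nontrivial bundle and modify it at $\infty$ along the flag spanned by the successive derivatives of a cyclic vector. The pole order then rises by at most the largest \emph{gap} between consecutive weights of the modification, however large the weights themselves may be. The main point is Theorem \ref{thm:dominance}: such a modification can be chosen to trivialize the bundle whenever its weights dominate the splitting type. The proof borrows the device, familiar from the Sato Grassmannian (cf.\ Segal--Wilson \cite{SW}), of showing that a $\tau$-function is nonzero by computing an extreme weighted homogeneous part.

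For Theorem \ref{thm:lower} we use a Jordan block in the monodromy to constrain the logarithmic lattices at $0$. This is the mechanism of Bolibruch's counterexamples to the Riemann--Hilbert problem \cite{AB} (see also Esnault--Hertling \cite{EH}). We combine it with an estimate for lattices of arbitrary pole order at a ramified irregular singularity.

\section{Connections, lattices, and basic properties}

Throughout, we write
$$
t=1/z\ ,\quad \delta=z\frac{d}{dz}\ ,\quad R=\CC[z,z^{-1}]\ ,\quad \OO=\CC[[t]]\ ,\quad K=\CC((t))\ .
$$
For $f\in K$, let $\deg f$ be the highest power of $z$ occurring in $f$, and let $\ct f$ be the constant term. Note that $\ct(\delta f)=0$.

\subsection{Lattices at infinity}
A \emph{differential module} over $K$ or $R$ is a free module $N$ of finite rank with an additive operator $\delta$ satisfying $\delta(fx)=(\delta f)x+f\delta x$. Submodules and morphisms of differential modules are understood to respect $\delta$. Over $K$, a \emph{lattice} is the $\OO$-span of a basis. A lattice induces a lattice in every subquotient.

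\begin{definition}
A lattice $\Lambda\subset N$ has \emph{order at most $\rho$} if $\delta\Lambda\subset z^\rho\Lambda$. If $B$ is the matrix of $\delta$ in a basis of $\Lambda$, the \emph{slope} of $\Lambda$ is
$$
\mu(\Lambda):=\frac{\re\ct\tr B}{\dim_K N}\ .
$$
\end{definition}

A change of basis with determinant $f$ adds $\delta f/f$ to $\tr B$, and $\ct(\delta f/f)=\deg f$. Hence the slope is well defined, it is increasing with respect to inclusion, and $\mu(z\Lambda)=\mu(\Lambda)+1$.

\subsection{Bundles on the projective line}
Let $M$ be a differential module of rank $n$ over $R$, and set $M_\infty=M\otimes_RK$. A \emph{logarithmic lattice} $W\subset M$ is a $\delta$-stable $\CC[z]$-submodule spanned by an $R$-basis of $M$. Its \emph{exponents} are the eigenvalues of $\delta$ on $W/zW$.

A logarithmic lattice $W$ and a lattice $\Lambda\subset M_\infty$ glue to a vector bundle $E=E(W,\Lambda)$ on $\PP^1$. By the Birkhoff--Grothendieck theorem, there are a basis $e_1,\dots,e_n$ of $W$ and integers $d_1\geq\dots\geq d_n$ such that
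\begin{equation}\label{eqn:type}
\Lambda=\bigoplus_{i=1}^n\OO\, t^{d_i}e_i\ ,\qquad E\simeq\bigoplus_{i=1}^n\OO_{\PP^1}(-d_i)\ .
\end{equation}
We call $d=(d_1,\dots,d_n)$ the \emph{type} of $E$. The bundle is trivial if and only if $W$ and $\Lambda$ have a common basis, or equivalently, $M_\infty=W\oplus t\Lambda$. From \eqref{eqn:type}, the slope $\mu(E)=\deg E/n$ is given by
\begin{equation}\label{eqn:fuchs}
\mu(E)=\mu(\Lambda)-(\text{the average real part of the exponents of }W)\ .
\end{equation}

The following translation of the problem is standard (cf.\ \cite{Sabbah}).

\begin{proposition}\label{prop:dictionary}
To the system \eqref{eqn:system} there corresponds a differential module $M$ over $R$, regular singular at $0$ and unique up to isomorphism, with the following properties.
\begin{enumerate}
\item $M_\infty$ has a lattice of order at most $r$.
\item $M$ has a logarithmic lattice whose exponents have real parts in $[0,1)$.
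\item The ranks of the composition factors of $M$ are the sizes of the irreducible constituents.
\item The system is meromorphically equivalent to a standard form of degree at most $\rho$ if and only if $E(W,\Lambda)$ is trivial for some logarithmic lattice $W$ and some lattice $\Lambda$ of order at most $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
The formula $\delta e_i=\sum_jA_{ij}e_j$ defines a meromorphic connection on a disk about $\infty$. The inclusion of the punctured disk in $\CC^\times$ is a homotopy equivalence, so the connection extends uniquely over $\CC^\times$. It extends across $0$ with a logarithmic pole and exponents as in (2) \cite{Deligne}, and the result is algebraic by GAGA. Let $M$ be its module of sections over $\CC^\times$. In the same way, a meromorphic subconnection or isomorphism defined near $\infty$ extends over $\CC^\times$. The extension is meromorphic at $0$ because the singularity there is regular, and so it is algebraic. This gives uniqueness, (3) and (4).
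\end{proof}

\subsection{Irreducible modules}
We need the usual bound on the instability of an irreducible connection (cf.\ \cite{Bolibruch:irr}).

\begin{lemma}\label{lem:irreducible}
Suppose $M$ is irreducible of rank $n$, $W$ is logarithmic, and $\Lambda$ has order at most $r$. Then every subsheaf $F\subset E=E(W,\Lambda)$ of rank $h$ satisfies
$$
\deg F\le h\,\mu(E)+\tfrac{r}{2}\,h(n-h)\ .
$$
\end{lemma}

\begin{proof}
In the basis \eqref{eqn:type} we have $\delta e_j\in z^{r+d_j}\Lambda$. The coefficient of $e_i$ in $\delta e_j$ is therefore a polynomial of degree at most $r+d_j-d_i$. If $d_i-d_{i+1}>r$, then $e_{i+1},\dots,e_n$ would span a submodule. So $d_i-d_{i+1}\le r$ for all $i$. Since $\deg F\le-\sum_{j>n-h}d_j$, we get
$$
\deg F-h\,\mu(E)\le\frac1n\sum_{i\le n-h<j}(d_i-d_j)\le\frac rn\sum_{i\le n-h<j}(j-i)=\frac r2\,h(n-h)\ .
$$
\end{proof}

\section{Cyclic lattices with controlled slopes}

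In this section and the next, fix $r\geq1$ and put $D=t^r\delta$. A lattice $\Lambda$ has order at most $r$ exactly when it is stable under $D$. Since
\begin{equation}\label{eqn:commute}
D(z^cx)=z^c(D+c\,t^r)x\ ,
\end{equation}
the operator $D$ then induces a $\CC$-linear endomorphism $\overline D$ of $\Lambda/t\Lambda$.

\begin{definition}
A lattice of order at most $r$ is \emph{cyclic} if $\overline D$ has a cyclic vector.
\end{definition}

We will need a cyclic lattice whose slopes are normalized in the way that exponents are normalized in Deligne's extension.

\begin{proposition}\label{prop:cyclic}
Let $N$ be a differential module over $K$ that has a lattice of order at most $r$, and fix a composition series of $N$. Then $N$ has a cyclic lattice which induces on every composition factor a lattice with slope in $[0,1)$.
\end{proposition}

\begin{proof}
Suppose first that $N$ is irreducible. Choose $v\ne0$ in a $D$-stable lattice, and set $\Lambda=\sum_{i\geq0}\OO D^iv$. This module is finitely generated and $D$-stable, and it spans $N$ by irreducibility. It is cyclic by construction. By \eqref{eqn:commute} the same holds for $z^c\Lambda$, and a suitable $c$ puts the slope in $[0,1)$.

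In general, let $N'$ be the first, irreducible, term of the series, and let $N''=N/N'$. By induction there are lattices $\Lambda'\subset N'$ and $\Lambda''\subset N''$ as in the statement. For a $K$-linear map $Y$ between differential modules, write $\nabla Y=\delta Y-Y\delta$, which is again $K$-linear. We claim that
\begin{equation}\label{eqn:onto}
\Hom_K(N'',N')=\nabla\Hom_K(N'',N')+z^{r-1}\Hom_\OO(\Lambda'',\Lambda')\ .
\end{equation}
A $\CC$-linear functional that kills the last summand has the form $X\mapsto\ct\tr(\varphi X)$, with $\varphi\in t^r\Hom_\OO(\Lambda',\Lambda'')$. We have $\ct\tr(\varphi\,\nabla Y)=-\ct\tr((\nabla\varphi)Y)$. So if the functional also kills the first summand, then $\varphi:N'\to N''$ is a morphism. If $\varphi\neq0$, it induces an isomorphism of $N'$ onto the top factor of the first term in the series of $N''$ that contains its image. Let $\Gamma$ be the lattice induced by $\Lambda''$ on this factor. The isomorphism carries $\Lambda'$ into $t^r\Gamma$, whence $0\le\mu(\Lambda')\le\mu(\Gamma)-r<0$. This contradiction proves \eqref{eqn:onto}.

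Now let $\sigma:N''\to N$ be a $K$-linear section. Then $\nabla\sigma\in\Hom_K(N'',N')$, and replacing $\sigma$ by $\sigma+Y$ adds $\nabla Y$ to it. By \eqref{eqn:onto} we may choose $\sigma$ so that $t^r\nabla\sigma$ lies in $\Hom_\OO(\Lambda'',\Lambda')$ and has any prescribed reduction $\overline X$ modulo $t$. The lattice $\Lambda=\Lambda'\oplus\sigma(\Lambda'')$ is then $D$-stable, it induces $\Lambda'$ and $\Lambda''$, and $\overline D$ is block triangular with off-diagonal block $\overline X$.

Let $v'$ and $v''$ be cyclic vectors for the diagonal blocks, and let $k=\dim_K N''$. Define $\overline X$ to vanish on $\overline D{}^iv''$ for $i<k-1$ and to send $\overline D{}^{k-1}v''$ to $v'$. Then $\sigma(v'')$ is a cyclic vector for $\Lambda/t\Lambda$.
\end{proof}

\section{Cyclic modifications and the dominance order}\label{sec:dominance}

\subsection{Formulation}
Let $\Lambda\subset M_\infty$ be a cyclic lattice, and let $v\in\Lambda$ reduce to a cyclic vector. Then $v,Dv,\dots,D^{n-1}v$ is a basis of $\Lambda$. For integers $\lambda_1\geq\dots\geq\lambda_n$, define the \emph{cyclic modification}
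$$
\Lambda(v,\lambda):=\bigoplus_{i=1}^n\OO\,z^{\lambda_i}D^{i-1}v\ .
$$

\begin{lemma}\label{lem:order}
If $a\geq0$ and $\lambda_i-\lambda_{i+1}\le a$ for all $i$, then $\Lambda(v,\lambda)$ has order at most $r+a$.
\end{lemma}

\begin{proof}
By \eqref{eqn:commute}, it suffices to check that $z^{\lambda_i-a}D^iv\in\Lambda(v,\lambda)$. For $i<n$ this is the hypothesis. For $i=n$ it follows from $D^nv\in\Lambda$ and $z^{\lambda_n}\Lambda\subset\Lambda(v,\lambda)$.
\end{proof}

Recall that $\lambda$ \emph{dominates} $d$ if $\lambda_1+\dots+\lambda_k\geq d_1+\dots+d_k$ for all $k$, with equality for $k=n$.

\begin{theorem}\label{thm:dominance}
Let $W$ be a logarithmic lattice, $\Lambda$ a cyclic lattice, and $d$ the type of $E(W,\Lambda)$. If $\lambda$ dominates $d$, then $E(W,\Lambda(v,\lambda))$ is trivial for some $v$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:dominance}}
We first put the flag in general position modulo $t$, and then perturb it to higher order.

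\subsubsection{Step I}
Let $e_i$ be as in \eqref{eqn:type}, and let $H_k\subset\Lambda/t\Lambda$ be spanned by the classes of $t^{d_j}e_j$ with $j>k$. We claim that there is a vector $\bar v$ such that, for every $1\le k\le n$, the vectors $\bar v,\overline D\bar v,\dots,\overline D{}^{k-1}\bar v$ span a complement to $H_k$.

Take a cyclic vector $u$, and set $u(x)=\exp(x\overline D)u$ for $x\in\CC$. Let $\phi_1,\dots,\phi_k$ be a basis of the annihilator of $H_k$. The vectors $u(x)$ span $\Lambda/t\Lambda$, so the entire functions $\phi_j(u(x))$ are linearly independent. Their Wronskian $\det\bigl(\phi_j(\overline D{}^{i-1}u(x))\bigr)$ is therefore not identically zero. A general $x$ works for all $k$, which proves the claim.

Lift $\bar v$ to $v_0\in\Lambda$, and put $f_i=D^{i-1}v_0$ for $1\le i\le n$.

\subsubsection{Step II}
We refer to $z^cf_i$ as the \emph{monomial} $(c,i)$, and we order the monomials by
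$$
\ell(c,i):=nc+i\ .
$$
Every nonzero element of $M_\infty$ has a largest, or \emph{leading}, monomial.

The image of $W\cap z^c\Lambda$ in $z^c\Lambda/z^{c-1}\Lambda\simeq\Lambda/t\Lambda$ is $H_k$, where $k$ is the number of $j$ with $d_j>c$. By Step I, the last nonzero coordinates of the nonzero vectors of $H_k$, in the basis $f_1,\dots,f_n$, occur exactly in the positions $k+1,\dots,n$. Hence the leading monomials of elements of $W$ are exactly the $(c,i)$ with $c\geq d_i$.

Choose $P$ such that $-P$ is less than all the $d_i$ and $\lambda_i$. Then $W\cap t^P\Lambda=0$, and
$$
\mathcal C:=\{(c,i)\mid -P<c<d_i\}
$$
is a basis of $M_\infty/(W+t^P\Lambda)$. In this quotient, a monomial outside $\mathcal C$ is a linear combination of strictly smaller monomials in $\mathcal C$.

\subsubsection{Step III}
Introduce complex parameters $x_{p,q}$, for $1\le p\le\lambda_1-\lambda_n$ and $1\le q\le n-1$, and set
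$$
v=v_0+\sum_{p,q}x_{p,q}\,t^pD^qv_0\ .
$$
Since $v\equiv v_0$ modulo $t\Lambda$, the vectors $D^{i-1}v$ form a basis of $\Lambda$. So $t\Lambda(v,\lambda)/t^P\Lambda$ has the basis $z^cD^{i-1}v$, indexed by
$$
\mathcal R:=\{(c,i)\mid -P<c<\lambda_i\}\ .
$$
Let $\Phi=(\Phi_{\alpha\beta})$, $\alpha\in\mathcal R$, $\beta\in\mathcal C$, be the matrix of the natural map
$$
t\Lambda(v,\lambda)/t^P\Lambda\longrightarrow M_\infty/(W+t^P\Lambda)\ .
$$
It is square because $\sum\lambda_i=\sum d_i$, and its entries are affine linear in the $x_{p,q}$. If $\det\Phi\neq0$, then $M_\infty=W\oplus t\Lambda(v,\lambda)$. Thus it suffices to show that $\det\Phi$ is not the zero polynomial.

Give $x_{p,q}$ the positive weight $np-q$. For $\alpha=(c,i)$, the constant term of $z^cD^{i-1}v$ is the monomial $\alpha$. By \eqref{eqn:commute}, the coefficient of $x_{p,q}$ is
$$
z^cD^{i-1}(t^pD^qv_0)\equiv z^{c-p}D^{i+q-1}v_0\pmod{z^{c-p-1}\Lambda}\ .
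$$
If $i+q\le n$, this is the monomial $(c-p,i+q)$ plus smaller ones, and $\ell(c-p,i+q)=\ell(\alpha)-(np-q)$. If $i+q>n$, it lies in $z^{c-p}\Lambda$, so all of its monomials have $\ell<\ell(\alpha)-(np-q)$.

Combining this with Step II, we see that every term of $\Phi_{\alpha\beta}$ has weight at most $\ell(\alpha)-\ell(\beta)$. For $\alpha=(c,i)$ and $\beta=(c',j)$, the part of exactly that weight is
$$
T_{\alpha\beta}=\begin{cases}
1&\text{if }\alpha=\beta\ ,\\
x_{c-c',\,j-i}&\text{if this is one of the parameters,}\\
0&\text{otherwise.}
\end{cases}
$$
Consequently, $\det T$ is the component of $\det\Phi$ of weight $\sum_{\mathcal R}\ell(\alpha)-\sum_{\mathcal C}\ell(\beta)$.

\subsubsection{Step IV}
It remains to prove that $\det T\neq0$. Put
$$
\mathcal A=\mathcal R\setminus\mathcal C=\{(c,i)\mid d_i\le c<\lambda_i\}\ ,\qquad
\mathcal B=\mathcal C\setminus\mathcal R=\{(c',j)\mid \lambda_j\le c'<d_j\}\ .
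$$
The rows of $T$ indexed by $\mathcal A$ have no nonzero constant entries, and each other row $\alpha$ has exactly one, in column $\alpha$. Hence the part of $\det T$ of ordinary degree $|\mathcal A|$ is, up to sign, the determinant of the submatrix $T'$ indexed by $\mathcal A\times\mathcal B$.

Let $\alpha=(c,i)\in\mathcal A$ and $\beta=(c',j)\in\mathcal B$. Then $i\neq j$. If $i>j$, the entry $T_{\alpha\beta}$ vanishes. If $i<j$, then
$$
\lambda_1>c\geq d_i\geq d_j>c'\geq\lambda_n\ ,
$$
so $T_{\alpha\beta}$ is the parameter $x_{c-c',j-i}$.

Set $\kappa(c,i)=Li-c$. For $L$ large, $\kappa$ is injective on $\mathcal A\cup\mathcal B$ and orders it first by the index $i$. By dominance, for each $k$ the set $\mathcal A$ has at least as many elements of index at most $k$ as $\mathcal B$ does. The order preserving bijection $\pi_0:\mathcal A\to\mathcal B$ therefore always raises the index, and it contributes a nonzero term to $\det T'$.

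Now substitute $x_{p,q}=\xi^{(Lq+p)^2}$, for an indeterminate $\xi$. A bijection $\pi:\mathcal A\to\mathcal B$ contributes either $0$ or $\pm\xi^{e(\pi)}$, where
$$
e(\pi)=\sum_{\alpha\in\mathcal A}\bigl(\kappa(\pi\alpha)-\kappa(\alpha)\bigr)^2\ .
$$
By the rearrangement inequality, $\pi_0$ is the unique bijection that minimizes $e$. Its term cannot cancel, so $\det T'\neq0$. This completes the proof. \qed

\section{Standard forms of small degree}

In this section we prove Theorem \ref{thm:upper}. Let $M$ be as in Proposition \ref{prop:dictionary}, and put $a=\lceil(mr+6)/n\rceil\geq1$.

\subsection{A bound on the splitting type}
Choose a composition series of $M$, with factors of ranks $m_b\le m$. Refine the induced filtration of $M_\infty$ to a composition series, and let $\Lambda$ be the cyclic lattice given by Proposition \ref{prop:cyclic}. Let $W$ be a logarithmic lattice whose exponents have real parts in $[0,1)$.

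The bundle $E=E(W,\Lambda)$ is filtered by subbundles, with quotients $E_b$ of rank $m_b$ to which Lemma \ref{lem:irreducible} applies. The lattice of $E_b$ at $\infty$ has slope in $[0,1)$, being an average of such slopes. By \eqref{eqn:fuchs}, $\mu_b:=\mu(E_b)$ lies in $(-1,1)$.

Let $F\subset E$ be a subbundle of rank $h$, and let $h_b$ be the rank of the subsheaf it induces in $E_b$. By Lemma \ref{lem:irreducible},
$$
\deg F-h\,\mu(E)\le\sum_bh_b\bigl(\mu_b-\mu(E)\bigr)+\frac r2\sum_bh_b(m_b-h_b)\ .
$$
For the first sum we have
$$
\sum_bh_b\bigl(\mu_b-\mu(E)\bigr)=\frac1n\sum_{b,b'}h_b(m_{b'}-h_{b'})(\mu_b-\mu_{b'})\le\frac{2h(n-h)}{n}\ .
$$
For the second, the Cauchy--Schwarz inequality gives
$$
\sum_bh_b(m_b-h_b)\le m\sum_b\Bigl(h_b-\frac{h_b^2}{m_b}\Bigr)\le\frac{m\,h(n-h)}{n}\ .
$$
Let $d$ be the type of $E$ and $\bar d=-\mu(E)$ its average. Taking $F=\bigoplus_{i>k}\OO_{\PP^1}(-d_i)$, we obtain
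\begin{equation}\label{eqn:polygon}
d_1+\dots+d_k-k\bar d\le\Bigl(\frac{mr}2+2\Bigr)\frac{k(n-k)}n\ .
\end{equation}

\subsection{Proof of Theorem \ref{thm:upper}}
Write $\sum_id_i-an(n-1)/2=nc+j$, with integers $c$ and $0\le j<n$. Define
$$
\lambda_i=\begin{cases}c+a(n-i)&\text{if }i\le n-j\ ,\\ c+a(n-i)+1&\text{if }i>n-j\ .\end{cases}
$$
Then $\sum\lambda_i=\sum d_i$ and $0\le\lambda_i-\lambda_{i+1}\le a$. Moreover,
$$
\lambda_1+\dots+\lambda_k-k\bar d=\frac{a\,k(n-k)}2-\frac{\min\{kj,\ (n-k)(n-j)\}}n\geq\Bigl(\frac{an}2-1\Bigr)\frac{k(n-k)}n\ .
$$
Since $an\geq mr+6$, comparison with \eqref{eqn:polygon} shows that $\lambda$ dominates $d$. By Theorem \ref{thm:dominance}, $E(W,\Lambda(v,\lambda))$ is trivial for some $v$. By Lemma \ref{lem:order}, $\Lambda(v,\lambda)$ has order at most $r+a$. Proposition \ref{prop:dictionary} (4) now gives the result. \qed

\begin{remark}
The lattice $W$ was never changed. So the constant term of the resulting standard form has eigenvalues with real parts in $[0,1)$.
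\end{remark}

\section{Systems that require large degree}\label{sec:examples}

\subsection{The construction}
Fix $r\geq1$ and $2\le m\le n/2$, and put $s=r-1/m>0$. Let $M_1$ be the free module over $R[\eps]/(\eps^2)$ with basis $e_1,\dots,e_m$. We make it a differential module of rank $2m$ over $R$ by letting $\delta$ commute with $\eps$ and setting
\begin{equation}\label{eqn:example}
\delta e_i=e_{i+1}+\eps e_i\quad(i<m)\ ,\qquad\delta e_m=(z^{rm-1}+\eps)\,e_1+\eps e_m\ .
\end{equation}
Let $Q$ have basis $u_1,\dots,u_{n-2m}$, with $\delta u_j=(z^r+\tfrac12)u_j$, and set $M=M_1\oplus Q$. This module is regular singular at $0$. In the basis
$$
t^{r(i-1)}e_i\ ,\qquad t^{r(i-1)}\eps e_i\ ,\qquad u_j\ ,
$$
it defines a system of size $n$ and Poincar\'e rank $r$.

Let $V=M_1/\eps M_1$, and let $\pi:M\to V$ be the projection. We keep the notation $e_i$ for the basis of $V$, so that there $\delta e_i=e_{i+1}$ and $\delta e_m=z^{rm-1}e_1$. Multiplication by $\eps$ identifies $V$ with a submodule of $M$. We will see that $V$ is irreducible. The constituents of $M$ are thus two copies of $V$, together with $n-2m$ modules of rank one.

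\subsection{Lattices in the irreducible constituent}
Define a degree function on $V_\infty$ by
$$
\deg\Bigl(\sum_if_ie_i\Bigr)=\max_i\bigl(\deg f_i+(i-1)s\bigr)\ .
$$
The numbers $(i-1)s$ are distinct modulo $\ZZ$, and $ms=rm-1$. It follows that
\begin{equation}\label{eqn:raise}
\deg(\delta x)=\deg x+s\qquad\text{for all }0\ne x\in V_\infty\ .
\end{equation}
In particular, $x,\delta x,\dots,\delta^{m-1}x$ have distinct degrees modulo $\ZZ$ and so form a basis. Hence $V_\infty$, and with it $V$, is irreducible. For a lattice $\Gamma\subset V_\infty$, let $h(\Gamma)$ be the largest degree of an element of $\Gamma$.

\begin{lemma}\label{lem:width}
Let $\Gamma\subset V_\infty$ have order at most $\rho$, and put $w=(m-1)(\rho-s)$. Then $\rho\geq r$, and every $x\in V_\infty\setminus\Gamma$ satisfies $\deg x\geq h(\Gamma)-w+1$.
\end{lemma}

\begin{proof}
Choose $g\in\Gamma$ of degree $h(\Gamma)$. By \eqref{eqn:raise}, the element $g_i=(t^\rho\delta)^ig\in\Gamma$ has degree $h(\Gamma)-i(\rho-s)$. So $\rho\geq s>r-1$. For $0\le i<m$ these degrees are distinct modulo $\ZZ$. Thus the $g_i$ form a basis of $V_\infty$, and $\deg\sum f_ig_i=\max(\deg f_i+\deg g_i)$. If $x=\sum f_ig_i\notin\Gamma$, then some $f_i$ has degree at least one, and the bound follows.
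\end{proof}

\subsection{The constraint at infinity}
For a lattice $\Lambda\subset M_\infty$, define two lattices in $V_\infty$ by
$$
\Gamma_1=\pi\bigl(\Lambda\cap(M_1)_\infty\bigr)\ ,\qquad\Gamma_2=\{x\in V_\infty\mid\eps x\in\Lambda\}\ .
$$
If $\Lambda$ has order at most $\rho$, then so do $\Gamma_1$ and $\Gamma_2$.

\begin{lemma}\label{lem:infinity}
Suppose $\Lambda$ has order at most $\rho$, and let $w$ be as in Lemma \ref{lem:width}. Then:
\begin{enumerate}
\item $h(\Gamma_1)\geq h(\pi\Lambda)-(n-2m)(\rho-r)$;
\item $h(\Gamma_2)\geq h(\Gamma_1)-w-\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with $g\in\Lambda$ such that $\deg\pi(g)=h(\pi\Lambda)$. If the coefficient $f$ of $u_j$ in $g$ is nonzero, replace $g$ by
$$
t^\rho\Bigl(\delta-z^r-\frac12-\frac{\delta f}{f}\Bigr)g\ .
$$
This element lies in $\Lambda$, because $\rho\geq r$ and $\delta f/f\in\OO$. Its $u_j$-coefficient vanishes, as does each $u_{j'}$-coefficient that vanished before. Since $s<r$, it follows from \eqref{eqn:raise} that $\deg\pi(g)$ has dropped by exactly $\rho-r$. After at most $n-2m$ such steps, $g$ lies in $(M_1)_\infty$.

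(2) Choose an $\OO$-linear section $\sigma:\Gamma_1\to\Lambda\cap(M_1)_\infty$, and extend it $K$-linearly. Then $\nabla\sigma=\eps X$ for an endomorphism $X$ of $V_\infty$ with $X\Gamma_1\subset z^\rho\Gamma_2$. For the section $\sigma_0(e_i)=e_i$, formula \eqref{eqn:example} gives $\nabla\sigma_0=\eps X_0$ with $\tr X_0=m$. Writing $\sigma=\sigma_0+\eps Y$, we find $\tr X=m+\delta(\tr Y)$. Hence $\ct\tr X=m\neq0$.

If $z^{\rho+1}\Gamma_2$ were contained in $\Gamma_1$, we would have $X\Gamma_1\subset t\Gamma_1$ and so $\ct\tr X=0$. Therefore there is $x\in\Gamma_2$ with $z^{\rho+1}x\notin\Gamma_1$. By Lemma \ref{lem:width}, $\deg x+\rho+1\geq h(\Gamma_1)-w+1$.
\end{proof}

\subsection{The constraint at the origin}

\begin{lemma}\label{lem:origin}
For every logarithmic lattice $W\subset M$ there is an integer $c$ such that
$$
z^c\eps e_1\in W\qquad\text{and}\qquad\pi(W)\subset z^c\bigoplus_{i=1}^m\CC[z]\,e_i\ .
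$$
\end{lemma}

\begin{proof}
Let $W_0$ be the logarithmic lattice spanned by the $e_i$, $\eps e_i$, and $u_j$, and denote completion at $z=0$ by a hat. On the $M_1$-part of $W_0/zW_0$, define a $\CC[\eps]$-linear operator $S$ by $Se_i=e_{i+1}$ for $i<m$ and $Se_m=\eps e_1$. Then $S$ is nilpotent with a single Jordan block, and $S^m=\eps$. By \eqref{eqn:example}, $\delta$ acts there as $S+S^m$, which is again nilpotent with a single Jordan block because $m\geq2$. On the $Q$-part, $\delta$ acts as $1/2$.

No two exponents of $W_0$ differ by a nonzero integer. Hence $\widehat W_0=H[[z]]\oplus H'[[z]]$, where $H\subset\widehat M_1$ and $H'\subset\widehat Q$ are the generalized eigenspaces of $\delta$ for $0$ and $1/2$. They map isomorphically onto the two parts of $W_0/zW_0$. In particular, the $\delta$-stable subspaces of $H$ are totally ordered by inclusion. Since $\eps$ commutes with $\delta$, the nonzero space $\eps H$ is one of them.

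The lattice $\widehat W$ is $\delta$-stable and lies between $z^l\widehat W_0$ and $z^{-l}\widehat W_0$ for some $l$. It is therefore the product of its intersections with the generalized eigenspaces $z^jH$ and $z^jH'$. Write $\widehat W\cap z^jH=z^jH_j$. The $H_j$ are $\delta$-stable and increase with $j$ from $0$ to $H$.

Let $c$ be the least integer with $H_c\supset\eps H$. Then $z^c\eps H[[z]]\subset\widehat W$, and $W=M\cap\widehat W$ gives the first assertion. For $j<c$ we must have $H_j\subset\eps H$. Since $\pi$ kills $\eps H$ and $H'$, it follows that $\pi(\widehat W)\subset z^c\pi(\widehat W_0)$, which gives the second.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
Suppose the system has a standard form of degree $\rho$. By Proposition \ref{prop:dictionary}, there are a logarithmic lattice $W$ and a lattice $\Lambda$ of order at most $\rho$ that have a common basis. By Lemma \ref{lem:width}, $a:=\rho-r\geq0$. Let $c$ be as in Lemma \ref{lem:origin}.

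The images of the common basis under $\pi$ span $V$, so one of them has a nonzero $e_m$-coefficient. That coefficient lies in $z^c\CC[z]$. Therefore
\begin{equation}\label{eqn:top}
h(\pi\Lambda)\geq c+(m-1)s\ .
\end{equation}
On the other hand, $W\cap t\Lambda=0$ and $z^c\eps e_1\in W$, so $z^{c+1}e_1\notin\Gamma_2$. Lemma \ref{lem:width} gives
\begin{equation}\label{eqn:bottom}
h(\Gamma_2)\le c+w\ .
\end{equation}
Combining \eqref{eqn:top} and \eqref{eqn:bottom} with the two parts of Lemma \ref{lem:infinity}, we get
$$
(m-1)s\le2w+\rho+(n-2m)a\ .
$$
Substituting $s=r-1/m$, $\rho=r+a$, and $w=(m-1)(a+1/m)$, this becomes
$$
(n-1)a\geq(m-2)r-\frac{3(m-1)}m>(m-2)r-3\ .
$$
Since $(n-1)a$ is an integer, it is at least $(m-2)r-2$. \qed

\begin{proof}[Proof of Corollary \ref{cor:excess}]
The bounds are Theorems \ref{thm:upper} and \ref{thm:lower}. Suppose $n\geq2r+8$. If $(m-2)r\geq2$, the two fractions differ by at most $(2r+8)/n\le1$. Otherwise the lower bound is $0$, while $mr+6\le2r+8$ makes the upper bound $1$. For the last assertion, both fractions tend to $\theta r$.
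\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three-halves}]
Take $m=n/2$, so that $Q=0$. The inequality $2m>3r+5$ is equivalent to
$$
\frac{(m-2)r-2}{2m-1}>\frac{r-1}2\ .
$$
By Theorem \ref{thm:lower}, the integer $\rho-r$ exceeds $(r-1)/2$, and so it is at least $r/2$.
\end{proof}

\end{document}
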